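\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\B}{\mathcal B}

\title{Four minimal spheres in every Riemannian three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yau conjectured in 1982 that every Riemannian three-sphere contains four embedded minimal two-spheres. Wang--Zhou found four when the metric is bumpy or has positive Ricci curvature, and two in general. We prove the conjecture for all smooth metrics. We also remove the Ricci hypothesis from Talipov's quantitative version, with larger constants: if \(R_g\ge\Lambda_0>0\) and no stable minimal sphere has an expanding neighborhood, the four spheres can be chosen with areas at most \(8\pi(2i+1)/\Lambda_0\), \(i=1,\ldots,4\). Without the condition on stable spheres, no such bound holds. As an application, the number of non-planar minimal spheres in an ellipsoid in \(\mathbb R^4\) tends to infinity as one semi-axis grows.
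\end{abstract}

\maketitle

\section{Introduction}

The following conjecture comes from S.-T. Yau's 1982 list of problems.

\begin{conjecture}[{Yau \cite[Problem 89]{Y}}]\label{conj}
Every Riemannian three-sphere contains at least four embedded minimal two-spheres.
\end{conjecture}

Below, metrics are smooth, a \emph{minimal sphere} is an embedded minimal two-sphere, and \(|\Sigma|\) denotes area. The first minimal sphere was constructed by Simon--Smith \cite{SS}. A second was found by White \cite{W} under positive Ricci curvature, and by Haslhofer--Ketover \cite{HK} for bumpy metrics. Wang--Zhou \cite{WZ1} settled Conjecture \ref{conj} for these two classes. They later obtained two minimal spheres for an arbitrary metric \cite{WZ2}, which to our knowledge is the best general result so far. Talipov \cite{T} made the positive Ricci case quantitative: if \(\Ric_g>0\) and \(R_g\ge\Lambda_0>0\), there are four minimal spheres with \(|\Sigma_i|\le12\pi(i+1)/\Lambda_0\).

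Following Song \cite{So}, we call a neighborhood of a minimal sphere \(\Sigma\) \emph{expanding} if it is foliated by \(\Sigma\) and by spheres whose mean curvature vectors are nonzero and point away from \(\Sigma\). A stable sphere with such a neighborhood is degenerate. So none exists if the metric is bumpy or has positive Ricci curvature.

Our main result is the following.

\begin{theorem}\label{thm:main}
Let \(g\) be any Riemannian metric on \(S^3\).
\begin{enumerate}
\item[(a)] There are four distinct minimal spheres \(\Sigma_1,\ldots,\Sigma_4\subset(S^3,g)\).
\item[(b)] Suppose that \(R_g\ge\Lambda_0>0\) and that no stable minimal sphere has an expanding neighborhood. Then they can be chosen so that
\[
|\Sigma_i|\le\frac{8\pi(2i+1)}{\Lambda_0},\qquad i=1,\ldots,4.
\]
If \(g\) has a stable minimal sphere, there is in addition a fifth minimal sphere, of area at most \(8\pi/\Lambda_0\).
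\end{enumerate}
\end{theorem}

For \(i=1\) the bound is the sharp one of Marques--Neves \cite{MN1}. When a stable sphere exists, the four smallest spheres in (b) satisfy bounds strictly below those of \cite{T}. When \(\Ric_g>0\) and \(i\ge2\), the constants of \cite{T} are better than ours. We do not determine the optimal constants for \(i\ge2\).

The hypothesis on stable spheres in (b) cannot be dropped, and Talipov's theorem fails if \(\Ric_g>0\) is relaxed to \(\Ric_g\ge0\).

\begin{theorem}\label{thm:example}
For every \(\Theta\ge4\pi\) there is a metric on \(S^3\), with nonnegative sectional curvature and \(R\ge1\), that has exactly one minimal sphere of area at most \(\Theta\).
\end{theorem}

The obstacle in Conjecture \ref{conj} is a stable sphere \(S\) with an expanding neighborhood, because min-max may return multiples of \(S\) \cite{WZ3}. Wang--Zhou \cite{WZ2} used families of spheres made of \(k\) sheets joined by necks, and observed that opening necks saves area when \(k\) is large. We use a polynomial version of their families. Their lower bounds come from an induction which assumes that \(S\) is the only minimal sphere. Our new ingredient is a local lower bound, obtained by transplanting competitors to a model manifold whose \(k\)-th Almgren--Pitts width is \(k|S|\). It produces, for all large \(k\), a min-max value slightly but strictly above \(k|S|\). The remaining stable spheres are handled with Song's cores and cylindrical ends \cite{So}, as in \cite[Section 8]{WZ1}.

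\subsection*{Applications.}
For \(a>b\ge c\ge d>0\), let
\[
E(a,b,c,d)=\left\{\frac{x_1^2}{a^2}+\frac{x_2^2}{b^2}+\frac{x_3^2}{c^2}+\frac{x_4^2}{d^2}=1\right\}\subset\mathbb R^4 .
\]
Yau \cite[Section 4]{Y1} asked whether all its minimal spheres are planar, that is, contained in hyperplanes. For large \(a\), Haslhofer--Ketover \cite{HK} found one non-planar minimal sphere and Talipov \cite{T} found three. Bettiol--Piccione \cite{BP} found arbitrarily many when two of \(b,c,d\) coincide. We remove the symmetry assumption.

\begin{theorem}\label{thm:ellipsoid}
Fix \(b,c,d\), and let \(A\) be the area of \(E(a,b,c,d)\cap\{x_1=0\}\). For each integer \(k\ge2\) and all large \(a\), the ellipsoid contains a non-planar minimal sphere whose area tends to \(kA\) as \(a\to\infty\). In particular, the number of non-planar minimal spheres tends to infinity.
\end{theorem}

\section{Main result}

We begin with the min-max results that we use. A \emph{decomposition} of a number \(L>0\) is an identity \(L=\sum m_l|\Sigma_l|\), with pairwise disjoint minimal spheres \(\Sigma_l\) and positive integers \(m_l\). It is \emph{reduced} if \(m_l=1\) whenever \(\Sigma_l\) is unstable.

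\smallskip\noindent
\textbf{(M1)} \cite[Section 7.1]{WZ1}. Let \(\Phi\) be a continuous map from a cube \(Y\) to the space of smooth balls in \((S^3,g)\), with the smooth topology. Let \(\mathbf L\) be the infimum of \(\max_Y|\partial\Psi|\) over all \(\Psi\) homotopic to \(\Phi\) relative to \(\partial Y\). If \(\mathbf L>\max_{\partial Y}|\partial\Phi|\), then \(\mathbf L\) has a reduced decomposition.

\smallskip\noindent
\textbf{(M2)} Let \(0<L_1(g)\le\cdots\le L_4(g)\) be the Simon--Smith widths of the space of two-spheres \cite{HK,WZ1}. They are continuous in \(g\). The family of all round spheres, moved by any continuous family of isotopies, is a competitor for \(L_4\). Each \(L_i\) has a reduced decomposition \cite[Section 7.2]{WZ1}. It also has a decomposition whose spheres have total index at most \(i\); see \cite{MN2} and \cite[Section 2]{HK}. If only finitely many minimal spheres have area at most \(L_{i+1}\), then \(L_i<L_{i+1}\). This is the Lusternik--Schnirelmann inequality of \cite[Section 8]{WZ1}, whose proof involves only varifolds of mass \(L_{i+1}\).

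\smallskip\noindent
\textbf{(M3)} Let \(M\) be a closed Riemannian three-manifold. The map \(\Omega\mapsto\partial\Omega\) is a double cover from the sets of finite perimeter to the mod \(2\) boundaries; let \(\bar\alpha\) be its Stiefel--Whitney class. A \emph{\(k\)-sweepout} is a flat-continuous map from a finite complex to the mod \(2\) boundaries which has no concentration of mass and pulls back \(\bar\alpha^k\) to a nonzero class \cite{MN3}. The width \(\omega_k(M)\) is the infimum over \(k\)-sweepouts of the supremum of the mass. It is a sum, with positive integer coefficients, of areas of closed embedded minimal surfaces \cite[Proposition 2.2]{IMN}.

\smallskip
We also need the local structure of a minimal sphere \(\Sigma\); see \cite{So}. If the first Jacobi eigenvalue is nonzero, graphs of small multiples of the first eigenfunction foliate a neighborhood. Their mean curvature vectors point away from \(\Sigma\) if it is unstable, and toward \(\Sigma\) if it is strictly stable. If the eigenvalue is zero, the implicit function theorem gives a foliation by spheres of constant mean curvature \(H(t)\), with \(H(0)=H'(0)=0\). When \(\Sigma\) is isolated among minimal spheres, \(H(t)\ne0\) for small \(t\ne0\). In all these cases we call a side of \(\Sigma\) \emph{contracting} or \emph{expanding}, according as the mean curvature vectors there point toward or away from \(\Sigma\).

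\smallskip\noindent
\textbf{(M4)} If two disjoint minimal spheres are expanding on the sides facing each other, then strictly between them lies a stable minimal sphere of smaller area than either. Indeed, pushing both inward gives a strictly mean convex shell, in which one minimizes area in the isotopy class of a boundary sphere \cite{MSY}.

\smallskip
Suppose now that \(g\) has finitely many stable minimal spheres, all isolated. A \emph{core} is a region \(N=S^3\setminus\bigcup_l\inter D_l\), where the \(D_l\) are disjoint closed balls bounded by minimal spheres that are contracting on the side of \(N\). We allow \(N=S^3\). There are finitely many cores, so one of them is minimal under inclusion. In the interior of a minimal core, every minimal sphere is expanding on both sides, since a contracting side would cut out a smaller core.

We will deduce Theorem \ref{thm:main} from the following statement.

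\begin{theorem}\label{thm:core}
Suppose that \((S^3,g)\) has finitely many stable minimal spheres, all isolated, and let \(N\) be a minimal core.
\begin{enumerate}
\item[(i)] If \(\inter N\) contains a stable minimal sphere, then \((S^3,g)\) contains infinitely many minimal spheres.
\item[(ii)] Otherwise \(\inter N\) contains four distinct minimal spheres \(\Sigma_1,\ldots,\Sigma_4\), and \(|\Sigma_i|\) is at most the area of some minimal sphere of index at most \(i\).
\end{enumerate}
\end{theorem}

Two formulas will be used repeatedly. On \(S^2\times I\), let \(g_t\) and \(dA_t\) be the metric and area form of the leaf \(S^2\times\{t\}\). After following the normal trajectories of the leaves, the metric takes the form \(\rho^2dt^2+g_t\). Put \(\gamma=\partial_t\log dA_t\), and let \(\theta\) be the angle between \(\partial_t\) and the normal of a surface \(\Sigma\). The Lie derivative of the metric along \(\partial_t\) has no mixed terms, so
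\begin{equation}\label{eq:div}
\operatorname{div}_\Sigma(\psi(t)\partial_t)=\psi'\sin^2\theta+\psi\,(\gamma+E\sin^2\theta),
\qquad |E|\le|\partial_t\log\rho|+|\partial_tg_t|.
\end{equation}

Next, let \(S^2\times I\) carry any metric. For \(e\in S^2\) and a function \(h\) on \(I\), put \(\Sigma_h=\{(x,t):x\cdot e=h(t)\}\). Parametrize \(\Sigma_h\) by \(t\) and the longitude about \(e\), and split the \(t\)-derivative into \(\partial_t\) and a vector tangent to the leaf. This gives
\begin{equation}\label{eq:area}
|\Sigma_h|\le\int_{S^2}\ \sum_{t:\,h(t)=x\cdot e}dA_t(x)+C_0\int_I\sqrt{(1-h^2)_+}\,dt,
\end{equation}
where \(C_0\) depends only on the metric. We call these the \emph{horizontal} and \emph{vertical} terms.

\subsection*{Attaching long ends.}
Let \(N\) be a core. On a collar of \(\partial D_l\) in \(N\), write \(g=\rho^2dt^2+g_t\), \(0\le t\le\tau\), with \(0<\gamma\le Ct\) for \(t>0\). For small \(\tau\), the balls \(B_l=D_l\cup\{0\le t\le\tau\}\) are disjoint. By the disc theorem, we may identify \(S^3\) with the unit sphere so that each \(B_l\) is a small round ball, and the collar coordinates extend to polar coordinates on it, up to reparametrizing the radius by \(t\).

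For large \(n\), define a smooth metric \(g^n\) as follows.
\begin{itemize}
\item Outside the balls \(\{t<2/n\}\), let \(g^n=g\).
\item On \(\{1/n\le t\le2/n\}\), let \(g^n=\vartheta_n(t)^2\rho^2dt^2+g_t\), where \(\vartheta_n\ge1\) equals \(1\) near both endpoints and \(\int\vartheta_n\,dt\ge n\).
\item On \(\{t\le1/n\}\), take any smooth extension, Euclidean near the center, for which \(\partial_t\) is orthogonal to the leaves and \(dA_t\) has positive \(t\)-derivative. This can be arranged by changing the leaf metrics conformally.
\end{itemize}
Then \(\gamma>0\) and \(dA_t\le dA_\tau\) throughout \(B_l\). If \(N=S^3\), put \(g^n=g\). The next lemma is a version of an argument in \cite{So}.

\begin{lemma}\label{lem:confine}
Given \(\Theta\), for all large \(n\) every \(g^n\)-minimal sphere of area at most \(\Theta\) is disjoint from the balls \(\{t\le2/n\}\). In particular, it is a \(g\)-minimal sphere in \(\inter N\).
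\end{lemma}

\begin{proof}
Let \(\Sigma_n\) be a sequence of counterexamples. A subsequence converges on compact subsets of \(\inter N\) to a stationary varifold \(V\). By monotonicity, \(V\) has density at least one on its support, and the convergence also holds locally in Hausdorff distance. Regard \(V\) as a varifold in \((S^3,g)\) with no mass on \(\partial N\).

We claim that \(V\) is stationary in \(S^3\). On a collar, define \(s\) by \(ds=\vartheta_n\,dt\), with \(\vartheta_n=1\) for \(t\ge2/n\). For \(t\ge1/n\) we have \(g^n=\rho^2ds^2+g_t\). So \eqref{eq:div} holds in the variable \(s\), with \(\gamma\) and \(E\) equal to those of \(g\) multiplied by \(dt/ds\in(0,1]\).

Fix a small \(\sigma>0\). Let \(\psi_0=(2\sigma-t)_+\) for \(t\ge2/n\). Continue it linearly in \(s\) down to \(0\) at \(t=1/n\), and by zero below. Take \(\psi=e^{-Ct}\psi_0\), with \(C\) large enough to absorb \(E\). Since \(\Sigma_n\) is minimal,
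\[
0\le\int_{\Sigma_n}e^{-Ct}\Big(\frac{d\psi_0}{ds}\sin^2\theta+C\psi_0\,t\Big).
\]
The region \(t\le2/n\) contributes at most \(C\sigma\Theta/n\). Let \(n\to\infty\), and put \(m(\sigma)=\|V\|(\{0<t\le2\sigma\})\). Then
\[
\int_{\{0<t<2\sigma\}}\sin^2\theta\,dV\le C\sigma\int_{\{0<t\le2\sigma\}}t\,d\|V\|\le C\sigma^2m(\sigma).
\]
By Cauchy--Schwarz, \(\sigma^{-1}\int_{\{0<t<2\sigma\}}|\nabla^Vt|\,dV\le Cm(\sigma)\), which tends to zero with \(\sigma\). Cutting off a test vector field between \(t=\sigma\) and \(t=2\sigma\) now proves the claim.

If the support of \(V\) met \(\partial N\), it would contain a component of \(\partial N\), by the strong maximum principle of Solomon--White \cite{SW}. The density there would be at least one, by upper semicontinuity. This contradicts \(\|V\|(\partial N)=0\).

Hence, for some \(\sigma>0\) and all large \(n\), \(\Sigma_n\) misses the leaves \(\{t=\sigma\}\). It cannot lie in a ball \(\{t<\sigma\}\), by the maximum principle and \(\gamma>0\). Being connected, it misses all these balls, a contradiction.
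\end{proof}

\begin{lemma}\label{lem:L4}
We have \(\sup_nL_4(g^n)<\infty\).
\end{lemma}

\begin{proof}
Write points of \(B_l\) as \(\sqrt{1-r^2}\,p_l+rx\), where \(0\le r\le r_0\) and \(x\in S^2\subset p_l^\perp\cong\mathbb R^3\). Consider the round spheres \(\{z:v\cdot z=s\}\), with \(|v|=1\), \(|s|\le1\) and \((v,s)\sim(-v,-s)\). Write \(v=w+v_0p_l\) with \(w\perp p_l\). On each \(B_l\) define
\[
X_v=q_w(r)\,\nabla^{S^2}(w\cdot x),\qquad q_w(r)=e^{-1/(r(r_0-r))}(w_1+w_2r+w_3r^2),
\]
and extend \(X_v\) by zero. This field is smooth and \(X_{-v}=X_v\). So moving each sphere by the time-\(\lambda\) flow of \(X_v\) gives a competitor for \(L_4\).

Outside the \(B_l\) nothing moves and \(g^n=g\), so the area there is uniformly bounded. If \(w=0\), the sphere meets \(B_l\) in at most one leaf. Otherwise the moved sphere meets \(B_l\) in \(\Sigma_h\), with \(e=w/|w|\) and
\[
h=\tanh\big(\artanh h_0+\lambda|w|q_w\big)\quad\text{on }\{|h_0|<1\},\qquad h_0=\frac{s-v_0\sqrt{1-r^2}}{r|w|}.
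\]
This family of functions is definable in the real exponential field. By o-minimality \cite{Wi}, each level set has at most \(m\) components, with \(m\) independent of \(n,\lambda,v,s\). The horizontal term in \eqref{eq:area} is therefore at most \(m|\partial B_l|\).

For fixed \(n\), the vertical term tends to zero uniformly as \(\lambda\to\infty\). To see this, take \(\lambda\to\infty\) along a convergent sequence of parameters \((v,s)\). If \(w\to0\), then all but at most one \(r\) eventually satisfy \(|h_0(r)|\ge1\). If the limit of \(w\) is nonzero, then for all but finitely many \(r\), either \(|h_0(r)|\ge1\) eventually or \(|h(r)|\to1\). Dominated convergence applies in both cases. Choosing \(\lambda\) large for each \(n\) finishes the proof.
\end{proof}

\subsection*{Spheres with many sheets.}
A \emph{slab} is a region \(S^2\times[-5,5]\subset S^3\) on which \(dA_t\le j(t)\,dA_0\), where \(j>0\) is continuous, even and strictly decreasing in \(|t|\), with \(j(0)=1\). Let \(A\) be the area of the central leaf. After a change of coordinates on \(S^2\), we may assume that \(dA_0\) is a constant multiple of the round area form.

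Fix \(k\ge2\). Let \(\B_\beta\) be the set of real monic polynomials of degree \(k\) whose complex roots all satisfy \(|z|\le\beta\), and put \(\B=\B_1\). Dilating the roots shows that \(\B\) is homeomorphic to a \(k\)-cube, with \(\B_\beta\) a concentric cube for \(\beta<1\). The boundary \(\partial\B_\beta\) consists of the polynomials whose largest root has modulus \(\beta\).

Fix \(e\in S^2\) and a smooth even function \(\xi\) that vanishes on \([-3,3]\), with \(\xi'>0\) on \((3,5]\) and \(\xi(4)=1\). For \(P\in\B\) and \(\lambda\ge1\), set
\[
h(t)=\tanh(\lambda P(t))+\xi(t)\operatorname{sign}P(t),\qquad\Sigma(\lambda,P)=\Sigma_h .
\]
We have \(|h|<1\) on \([-3,3]\). On each side of this interval, \(|h|\) increases and crosses \(1\) once, transversally. Hence \(\Sigma(\lambda,P)\) is a smooth embedded sphere inside the slab, depending continuously on \((\lambda,P)\). Let \(\Omega(\lambda,P)\) be the ball it bounds that meets the slab in \(\{x\cdot e<h(t)\}\). As \(\lambda\to\infty\), its part in the slab converges in \(L^1\) to \(\{P(t)>0\}\), uniformly in \(P\).

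The function \(h\) has at most \(k\) intervals of strict monotonicity, so it takes each value at most \(k\) times. Since \(x\cdot e\) is uniformly distributed on \([-1,1]\), \eqref{eq:area} gives
\begin{equation}\label{eq:poly}
|\Sigma(\lambda,P)|\le\frac A2\int_{-1}^1\sum_{h(t)=y}j(t)\,dy+C_0\int_{-5}^5\sech(\lambda P)\,dt .
\end{equation}

\begin{lemma}\label{lem:upper}
Put \(\kappa=\frac A4(1-j(1/2))\).
\begin{enumerate}
\item Fix \(k\) and \(\beta\in(0,1]\). As \(\lambda\to\infty\), we have \(|\Sigma(\lambda,P)|\le kA+o(1)\) uniformly on \(\B\), and \(|\Sigma(\lambda,P)|\le(k-1+j(\beta/2))A+o(1)\) uniformly on \(\B\setminus\inter\B_\beta\).
\item Let \(0<\varepsilon<\kappa\). There is \(k_0\), depending only on \(\varepsilon\) and the slab, such that for each \(k\ge k_0\) there is \(\lambda_k\) with the following properties. On \(\B\times[\lambda_k,\infty)\) the area is at most \(kA+\varepsilon\). It is at most \(kA-\kappa\) if moreover \(P\in\partial\B\) or \(\lambda=\lambda_k\).
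\end{enumerate}
\end{lemma}

\begin{proof}
The horizontal term in \eqref{eq:poly} is always at most \(kA\). For the vertical term we use P\'olya's inequality \cite{P}: for a monic polynomial of degree \(k\), the set \(\{t\in\mathbb R:|P(t)|\le\sigma^k\}\) has measure at most \(4\sigma\).

Suppose that \(P\) has a root \(z_0\) with \(|z_0|\ge\beta\), and let \(|c|<\lambda(\beta/2)^k\). Then \(\lambda P-c\) has a complex root of modulus greater than \(\beta/2\); otherwise evaluating at \(z_0\) would give \(|c|\ge\lambda(\beta/2)^k\). The solutions of \(h=\tanh c\) lie in \([-3,3]\), so they are roots of \(\lambda P-c\). Therefore
\begin{equation}\label{eq:lose}
\sum_{h(t)=\tanh c}j(t)\le k-1+j(\beta/2).
\end{equation}
Together with P\'olya's inequality, this proves (1).

For (2), put \(\sigma=\min\{1/2,\varepsilon/(8C_0)\}\) and \(\lambda_k=k\sigma^{-k}\). If \(\lambda\ge\lambda_k\), then \(|\lambda P|\ge k\) outside a set of measure \(4\sigma\). So the vertical term is at most \(C_0(4\sigma+10\sech k)\le\varepsilon\) for large \(k\). It remains to bound the horizontal term by \(kA-2\kappa\) in the two special cases. If \(P\in\partial\B\), this follows from \eqref{eq:lose} with \(\beta=1\), applied to the values \(|y|\le1/2\).

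Now let \(\lambda=\lambda_k\), \(m=\lfloor k/2\rfloor\) and \(s=\sigma^2/8\). If \(P'\) has fewer than \(m\) zeros in \([-s,s]\), then \(h\) takes each value at most \(m\) times there. Otherwise, since all zeros of \(P'\) lie in the unit disc, on \([-s,s]\) we have
\[
|h'|\le\lambda_k|P'|\le k^2\sigma^{-k}(2s)^m2^{k-1-m}\le k^2\sigma^{-k}(4s)^m\le k^2\sigma^{-1}2^{-m}\le1
\]
for large \(k\). Then \(h([-s,s])\) has length at most \(1\). In both cases, for \(y\) in a subset of \([-1,1]\) of measure at least \(1\), at most \(k/2\) solutions of \(h=y\) lie in \([-s,s]\). So the horizontal term is at most \(kA-\frac{kA}4(1-j(s))\), which is below \(kA-2\kappa\) for large \(k\).
\end{proof}

\subsection*{A local lower bound.}
We start with a standard fact about long cylinders.

\begin{lemma}\label{lem:bisect}
Let \(S\) be a Riemannian two-sphere of area \(A\), and let \(0<\varepsilon<1\). If \(L\) is large, every set filling half the volume of \(S\times(0,L)\) has relative perimeter at least \((1-\varepsilon)A\).
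\end{lemma}

\begin{proof}
Assume that the perimeter is at most \(A\), and let \(v(t)\) be the fraction of \(S\times\{t\}\) lying in the set. The coarea formula and the isoperimetric inequality on \(S\) bound \(\int\min\{v,1-v\}\,dt\) independently of \(L\). Since \(v\) has mean \(1/2\), for large \(L\) both \(\{v<\varepsilon/2\}\) and \(\{v>1-\varepsilon/2\}\) have positive measure. The perimeter is at least \(A\) times the total variation of \(v\).
\end{proof}

Let \(\hat g=\hat\rho^2dt^2+\hat g_t\) be a metric on \(S^2\times\mathbb R\) whose leaves all have the same area form, and which equals \(dt^2+\hat g_0\) for \(|t|\ge2\). A \emph{\(\delta\)-weight} is a smooth function \(f\) on \([-\ell,\ell]\) such that
\[
\tfrac12\le f\le f(0)=1,\qquad tf'(t)<0\ \text{ for }t\ne0,\qquad|f'(t)|\le\delta\min\{t^2,1\}.
\]
Close up \((S^2\times[-\ell,\ell],f\hat g)\) with two balls, over which \(t\) extends as a radial coordinate with \(t\gamma<0\). We call the resulting three-sphere \(M\) a \emph{model}.

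The next lemma is related to the rigidity theorem of \cite{WZ3}, which treats surfaces of index at most two and area at most twice that of the central leaf. The proof here is different.

\begin{lemma}\label{lem:model}
Given \(\hat g\) and \(\Theta\), there are \(\delta_0,\ell_0>0\) with the following property. If \(\ell\ge\ell_0\) and \(f\) is a \(\delta_0\)-weight, then every connected closed embedded minimal surface \(\Sigma\subset M\) of area at most \(\Theta\) equals \(\{t=0\}\).
\end{lemma}

\begin{proof}
We may assume \(\delta_0\le1\). All constants below depend only on \(\hat g\) and \(\Theta\). By the maximum principle, \(\Sigma\) meets \(\{t=0\}\). In \(\{|t|\le\ell\}\) it has bounded mean curvature with respect to \(\hat g\). By monotonicity, a ball of radius \(r\le1\) centered on \(\Sigma\) and contained in this region carries area at least \(cr^2\). Hence \(T=\max_\Sigma|t|\le C\), provided \(\ell_0\) is large.

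Apply the Michael--Simon inequality \cite{MS} to \(u^2\), and use H\"older's inequality to absorb the lower order term. This gives \(m_0>0\) such that
\begin{equation}\label{eq:sob}
\|u\|_{L^4(\Sigma)}\le C\|\nabla u\|_{L^2(\Sigma)}
\end{equation}
for each Lipschitz function \(u\) that vanishes outside a set of area at most \(m_0\).

Suppose that \(T>0\), say \(T=\max_\Sigma t\). Divide \((0,T)\) into \(\lceil\Theta/m_0\rceil\) equal open intervals. One of them, \(I\), of length \(\varrho\ge cT\), satisfies \(|\Sigma\cap\{t\in I\}|\le m_0\). Let \(\psi_0(t)\) be the length of \(I\cap(-\infty,t)\). Integrate \eqref{eq:div} over \(\Sigma\) with \(\psi=e^{Ct}\psi_0\), where \(C\) absorbs \(E\). Since \(\gamma=f'/f\), we get
\[
\int_{\Sigma\cap\{t\in I\}}\sin^2\theta\le C\varrho\,\delta_0T^2\le C\delta_0\varrho^3.
\]
So \(u=\operatorname{dist}(t,\mathbb R\setminus I)\) satisfies \(\|\nabla u\|_{L^2}^2\le C\delta_0\varrho^3\).

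On the other hand, \(\Sigma\) is connected, so it contains a point where \(t\) is the midpoint of \(I\). Monotonicity at that point gives \(\|u\|_{L^4}^4\ge c\varrho^6\). By \eqref{eq:sob}, \(c\varrho^3\le C\delta_0\varrho^3\), which is false for small \(\delta_0\).
\end{proof}

Let \(S\) be an isolated stable minimal sphere of area \(A\) that is expanding on both sides. Its first Jacobi eigenvalue is zero, so \(H(0)=H'(0)=0\). Since \(H\) changes sign at \(0\), also \(H''(0)=0\). After rescaling \(t\), a small neighborhood of \(S\) is therefore a slab \(U\) with
\begin{equation}\label{eq:quartic}
g=\rho^2dt^2+g_t,\qquad dA_t=J\,dA_0,\qquad1-C_1t^4\le J\le1 .
\end{equation}
Here we take \(j(t)=\max_{x,\pm}J(x,\pm t)\).

\begin{proposition}\label{prop:key}
Let \(0<\varepsilon<\kappa\), and let \(k\ge k_0\) be as in Lemma \ref{lem:upper}(2) for the slab \(U\). Then, for every metric on \(S^3\) that agrees with \(g\) on \(U\), some number in \((kA,kA+\varepsilon]\) has a decomposition.
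\end{proposition}

\begin{proof}
We write \(g\) for the given metric.

\emph{Step 1: a model with \(\omega_k\ge kA\).}
On \(\{|t|\le1\}\) put \(\hat g=J^{-1}g\). Extend it to \(S^2\times\mathbb R\) as above, with all leaves having area form \(dA_0\). Fix a smooth even function \(\zeta\le2\) with bounded derivative, such that \(\zeta(s)=s^4\) on \([-1,1]\) and \(\zeta'>0\) on \((0,\infty)\). Put
\[
f(t)=1-(C_1+1)\,\delta^4\zeta(t/\delta).
\]
For small \(\delta\) this is a \(C\delta\)-weight, and \(f\to1\) uniformly as \(\delta\to0\). By \eqref{eq:quartic}, the metric of the model \(M\) satisfies
\begin{equation}\label{eq:smaller}
f\hat g\le(1-t^4)\,g\qquad\text{on }\{|t|\le\delta\}.
\end{equation}

Choose \(k\) disjoint long cylinders in \(\{2\le t\le\ell\}\). Every \(k\)-sweepout has a member that bisects the \(\hat g\)-volume of each of them. Indeed, the \(k\) volume differences define an odd map from the double cover to \(\mathbb R^k\), which must vanish because \(\bar\alpha^k\ne0\). By Lemma \ref{lem:bisect}, \(\omega_k(M)>(k-1)A\) when \(\delta\) is small and \(\ell\) is large.

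Fix such \(\delta<1\) and \(\ell\) for which Lemma \ref{lem:model} also applies with \(\Theta=kA\). If \(\omega_k(M)<kA\), then (M3) makes \(\omega_k(M)\) an integer multiple of \(A\), which is impossible. Hence
\begin{equation}\label{eq:omega}
\omega_k(M)\ge kA .
\end{equation}

\emph{Step 2: transplanting to the model.}
Let \(G_\pm\) be the two components of \(S^3\setminus\{|t|\le\delta/2\}\). Choose a continuous \(\chi:S^3\to[0,1]\) that vanishes on \(\{|t|\le\delta/4\}\) and equals \(1\) on \(G_\pm\). For a smooth domain \(\Omega\subset S^3\), put \(\mu(\Omega)=\int_{\partial\Omega}\chi\).

Suppose that \(\mu(\Omega)\le r\), with \(r\) small. By the relative isoperimetric inequality, in each of \(G_\pm\) either \(\Omega\) or its complement has volume at most \(C\mu(\Omega)^{3/2}\). Define \(\Omega^*\subset M\) to agree with \(\Omega\) on \(\{|t|<\delta\}\), and to contain \(\{\pm t\ge\delta\}\) exactly when \(\Omega\) fills most of \(G_\pm\). The map \(\Omega\mapsto\Omega^*\) is \(L^1\)-continuous on \(\{\mu\le r\}\). We claim that, for \(c_0=\frac12(\delta/4)^4\) and \(r\) small,
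\begin{equation}\label{eq:cut}
|\partial\Omega^*|_M\le|\partial\Omega|_g-c_0\,\mu(\Omega).
\end{equation}

The new boundary on the leaf \(\{t=\delta\}\) is the inner trace of whichever of \(\Omega\) and its complement is small in \(G_+\). Take a vector field of length at most one, supported in \(G_+\), that is the unit normal along this leaf. By the divergence theorem, the \(g\)-area of the trace is at most
\[
|\partial\Omega\cap(G_+\setminus\{|t|<\delta\})|_g+C\mu(\Omega)^{3/2}.
\]
The same holds at \(t=-\delta\). Using \eqref{eq:smaller} and \(t^4\ge2c_0\chi\), we obtain
\[
|\partial\Omega^*|_M\le\int_{\partial\Omega}(1-2c_0\chi)+C\mu(\Omega)^{3/2}.
\]
This gives \eqref{eq:cut}. Fix such an \(r\), and put \(\eta=c_0r/4\).

\emph{Step 3: the min-max value.}
Put \(\beta=\delta/8\). For \(P\in\B_\beta\) and \(|t|\ge\delta/4\), we have \(|P|\ge\beta^k\), and \(|h|\) increases with \(|t|\). By \eqref{eq:area}, \(\mu(\Omega(\lambda,P))\to0\) uniformly on \(\B_\beta\) as \(\lambda\to\infty\). By Lemma \ref{lem:upper}(1), there are \(\eta_1\in(0,\kappa)\) and \(\lambda^*>\lambda_k\) such that, for all \(\lambda\ge\lambda^*\),
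\begin{itemize}
\item \(\mu(\Omega(\lambda,P))\le r/2\) and \(|\Sigma(\lambda,P)|<kA+\eta\) on \(\B_\beta\);
\item \(|\Sigma(\lambda,P)|\le kA-\eta_1\) on \(\B\setminus\inter\B_\beta\).
\end{itemize}

Consider the family \(\Omega(\lambda,P)\) on the cube \(Y=\B\times[\lambda_k,\lambda^*]\), and let \(Z=\B_\beta\times\{\lambda^*\}\). By Lemma \ref{lem:upper}(2), the number \(\mathbf L\) of (M1) is at most \(kA+\varepsilon\). The area is less than \(kA+\eta\) on \(Z\), and at most \(kA-\eta_1\) on the closure of \(\partial Y\setminus Z\). By (M1), it suffices to show that \(\mathbf L\ge kA+\eta\).

Suppose that a family \(\Psi\) on \(Y\) has the same boundary values and satisfies \(|\partial\Psi|\le kA+\eta\). Subdivide \(Y\) into cubes on which \(\mu\circ\Psi\) oscillates by less than \(r/2\), with \(Z\) a subcomplex. Let \(W\) be the mod \(2\) sum of the \((k+1)\)-cubes on which \(\mu\circ\Psi\le r\). It contains every cube meeting \(Z\), so \(\partial W=Z+\Gamma\), where each face of \(\Gamma\) is of one of two kinds.
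\begin{itemize}
\item It lies in the closure of \(\partial Y\setminus Z\). Then \(|\partial\Psi^*|_M\le kA-\eta_1\) on it, by \eqref{eq:cut}.
\item It is a face of a cube outside \(W\). Then \(\mu\circ\Psi>r/2\) on it, and \eqref{eq:cut} gives \(|\partial\Psi^*|_M\le kA+\eta-c_0r/2=kA-\eta\).
\end{itemize}
Extend \(\Psi^*\) from \(W\) to \(\B_\beta\times[\lambda^*,\infty]\) by \(\Omega(\lambda,P)^*\), with the value \(\{P(t)>0\}\subset M\) at \(\lambda=\infty\). The extension is \(L^1\)-continuous. On \(\partial\B_\beta\times[\lambda^*,\infty]\) its perimeter is at most \(kA-\eta_1\), by \eqref{eq:cut} and lower semicontinuity.

Let \(\mathbb{RP}^k\) be the projective space of polynomials of degree at most \(k\). The map \([P]\mapsto\partial\{P(t)>0\}\) is the standard \(k\)-sweepout of \(M\) \cite{MN3}, and \(\bar\alpha^k\) evaluates to \(1\) on it. View \(\B_\beta\) as a cell in \(\mathbb{RP}^k\). A polynomial outside \(\inter\B_\beta\) has at most \(k-1\) roots in \((-\beta,\beta)\). So its mass is at most
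\[
(k-1)A+\sup_{|s|\ge\beta}|\{t=s\}|_M<kA .
\]
Add to this cycle the boundary of the chain \(W+\B_\beta\times[\lambda^*,\infty]\). The result is a homologous cycle, parametrized by
\[
(\mathbb{RP}^k\setminus\inter\B_\beta)\ +\ \partial\B_\beta\times[\lambda^*,\infty]\ +\ \Gamma,
\]
and the supremum of its mass is less than \(kA\).

This cycle has no concentration of mass. On the first piece each member consists of at most \(k\) leaves. On the second, the proof of \eqref{eq:area} bounds the mass in a ball of radius \(\varrho\) by \(C(k\varrho^2+\varrho)\). On the third we have a compact family of smooth surfaces, cut along two fixed leaves. Thus it is a \(k\)-sweepout, which contradicts \eqref{eq:omega}.
\end{proof}

\subsection*{Proofs of the theorems.}

\begin{proof}[Proof of Theorem \ref{thm:core}]
(i) Let \(S\subset\inter N\) be stable, with area \(A\). It is expanding on both sides, so we may fix a slab \(U\subset\inter N\) around it as in \eqref{eq:quartic}. Suppose that \(g\) has only finitely many minimal spheres, with areas \(A_1,\ldots,A_p\).

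Consider the set of \(k\) for which \((kA,kA+\varepsilon]\) contains an integer multiple of \(A_l\). If \(A/A_l\) is rational, it is empty for small \(\varepsilon\). Otherwise it has density \(\varepsilon/A_l\), by equidistribution. We can therefore fix \(\varepsilon<\kappa\), and then \(k\ge k_0\), so that \((kA,kA+\varepsilon]\) contains no integer multiple of any \(A_l\).

Take \(n\) so large that \(g^n=g\) on \(U\) and Lemma \ref{lem:confine} holds with \(\Theta=kA+\varepsilon\). Every \(g^n\)-minimal sphere of area at most \(\Theta\) is then a \(g\)-minimal sphere in \(\inter N\), and so is expanding on both sides. Any two of these spheres intersect. Otherwise, applying (M4) repeatedly would give infinitely many of them, with strictly decreasing areas.

By Proposition \ref{prop:key} applied to \(g^n\), some number in \((kA,kA+\varepsilon]\) has a decomposition. This decomposition has a single term, so the number is an integer multiple of some \(A_l\). This is a contradiction.

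(ii) By Lemma \ref{lem:L4}, choose \(\Theta>1+\sup_nL_4(g^n)\). Fix \(n\) as in Lemma \ref{lem:confine}. Then \(g^n\) has no stable minimal sphere of area at most \(\Theta\).

Approximate \(g^n\) smoothly by metrics \(g'\) for which the areas of distinct connected closed embedded minimal surfaces are rationally independent. Such metrics are generic; see \cite[Section 8]{MN4} and \cite[proof of Proposition 41]{Ma}. By compactness of stable minimal spheres, \(g'\) has no stable minimal sphere of area at most \(L_4(g')\) once it is close to \(g^n\). By (M4), every decomposition of \(L_i(g')\) then has a single term.

Now (M2) gives \(L_i(g')=|\Sigma|=m|\Sigma'|\), where \(\Sigma'\) has index at most \(i\). Rational independence forces \(\Sigma=\Sigma'\). Let \(g'\to g^n\) and apply Sharp's compactness theorem \cite{Sh}. A limit of multiplicity at least two would be stable, so the convergence is smooth. Hence \(L_i(g^n)\) is the area of a \(g^n\)-minimal sphere of index at most \(i\).

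For each \(i\), either infinitely many \(g^n\)-minimal spheres have area at most \(L_i(g^n)\), or \(L_1(g^n)<\cdots<L_i(g^n)\) by (M2). In both cases at least \(i\) of them have area at most \(L_i(g^n)\). By Lemma \ref{lem:confine}, all these spheres lie in \(\inter N\), in an open set where \(g^n=g\). This proves (ii).
\end{proof}

In the next lemma, the use of \cite{KNPP} follows Talipov \cite{T}. The reduction to nonnegative potentials is in the spirit of \cite{GNS}.

\begin{lemma}\label{lem:index}
If \(R_g\ge\Lambda_0>0\), a minimal sphere \(\Sigma\) of index at most \(i\) satisfies \(|\Sigma|\le8\pi(2i+1)/\Lambda_0\).
\end{lemma}

\begin{proof}
Put \(q=\Ric(\nu,\nu)+|\mathrm{II}|^2=\frac12(R_g+|\mathrm{II}|^2)-K_\Sigma\). By Gauss--Bonnet, \(\frac12\Lambda_0|\Sigma|\le4\pi+\int q\). So it suffices to prove \(\int q\le8\pi i\). For \(i=0\), test the second variation with a constant.

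Let \(i\ge1\) and \(\int q>0\). Then \(\int(\frac12|\nabla v|^2-qv)\) is coercive on \(\{v\in H^1(\Sigma):v\le0\}\). Its minimizer solves an obstacle problem. It lies in \(W^{2,p}\) for all \(p<\infty\), and \(\tilde q=q+\Delta v\) is bounded, nonnegative, and zero where \(v<0\). For smooth \(\phi\), integration by parts gives
\[
\begin{aligned}
\int\big(|\nabla(e^v\phi)|^2-qe^{2v}\phi^2\big)&=\int e^{2v}\big(|\nabla\phi|^2-(\tilde q+|\nabla v|^2)\phi^2\big)\\
&\le\int\big(|\nabla\phi|^2-\tilde q\phi^2\big).
\end{aligned}
\]
So \(-\Delta-\tilde q\) has at most \(i\) negative eigenvalues. Hence the \(i\)-th nonzero eigenvalue of \(-\Delta\phi=\lambda\tilde q\phi\) is at least \(1\).

By \cite{KNPP}, for every metric on \(S^2\) the \(i\)-th nonzero Laplace eigenvalue times the area is at most \(8\pi i\). This extends by approximation to bounded nonnegative conformal factors. Therefore \(\int q=\int\tilde q\le8\pi i\).
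\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) We may assume that there are finitely many minimal spheres. Then Theorem \ref{thm:core} applies. Case (i) cannot occur, and case (ii) gives four minimal spheres.

(b) By Lemma \ref{lem:index}, stable minimal spheres have area at most \(8\pi/\Lambda_0\). If infinitely many minimal spheres have area at most \(24\pi/\Lambda_0\), we are done. Otherwise the stable ones are finite in number and isolated. Let \(N\) be a minimal core. A stable sphere in \(\inter N\) would have an expanding neighborhood, so there is none. Theorem \ref{thm:core}(ii) and Lemma \ref{lem:index} give the four spheres and their area bounds.

If \(g\) has a stable minimal sphere, then \(N\ne S^3\). A component of \(\partial N\) is stable, and is the fifth sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Apply Lemma \ref{lem:model} with \(\hat g=dt^2+g_{S^2}\), where \(g_{S^2}\) is the unit round metric. Take \(\ell=\ell_0\) and \(f=1-\varepsilon t^4\), which is a \(\delta_0\)-weight for small \(\varepsilon\).

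In arclength the metric is \(ds^2+\varphi^2g_{S^2}\), with \(\varphi=\sqrt f\). The derivative \(\varphi_s=\frac12(\log f)'\) is small and decreasing. Close up with almost hemispherical caps, keeping \(\varphi\) concave. The curvatures of the radial and tangential planes are \(-\varphi_{ss}/\varphi\ge0\) and \((1-\varphi_s^2)/\varphi^2\), and the latter is close to \(1\) everywhere. So the sectional curvature is nonnegative and \(R\ge1\). By Lemma \ref{lem:model}, the only minimal sphere of area at most \(\Theta\) is \(\{t=0\}\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ellipsoid}]
Put \(x_1=at/6\), and identify each leaf with \(S=\{x_1=0\}\) by scaling. This makes \(\{|t|\le5\}\) a slab with \(j(t)=1-t^2/36\).

Fix \(0<\varepsilon<1/(400k)\), and take \(L\) from Lemma \ref{lem:bisect}. Let \(I_1,\ldots,I_k\) be consecutive \(t\)-intervals of length \(6L/a\), starting at \(0\). As \(a\to\infty\), each region \(S^2\times I_i\) converges smoothly to the product \(S\times(0,L)\). Define
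\[
F(\Omega)=\Big(\int_{S^2\times I_i}(2\cdot\mathbf 1_\Omega-1)\,dA_0\,dt\Big)_{i=1}^k\in\mathbb R^k .
\]
For large \(a\), \(F(\Omega)=0\) implies \(|\partial\Omega|\ge(1-2\varepsilon)kA\). Fix such an \(a\).

On \(\B\), the map \(P\mapsto F(\{P>0\})\) vanishes only at the polynomial whose roots are the midpoints of the \(I_i\). It is a local diffeomorphism there, so its degree is \(\pm1\). For large \(\lambda\), the same degree is attained by \(P\mapsto F(\Omega(\lambda,P))\). Thus every family on \(\B\) with the same boundary values has a member with \(F=0\). Together with Lemma \ref{lem:upper}(1), this shows that for large \(\lambda\) the min-max value satisfies
\[
(1-2\varepsilon)kA\le\mathbf L\le kA+\varepsilon .
\]
The boundary areas are at most \(kA-A/144+o(1)\), which is less than \((1-2\varepsilon)kA\). So (M1) applies.

The ellipsoid has positive Ricci curvature, and hence no stable minimal sphere. By (M4), the reduced decomposition of \(\mathbf L\) is the area of a single minimal sphere. Since \(\varepsilon\) is arbitrary, we obtain minimal spheres whose areas tend to \(kA\) as \(a\to\infty\).

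It remains to see that they are non-planar for large \(a\). Each meets \(S\), by the maximum principle, and has bounded diameter, by monotonicity. A subsequence therefore converges, as varifolds, in the cylinder \(S\times\mathbb R\). If the spheres were hyperplane sections, the limit would be a compact hyperplane section of the cylinder with multiplicity one. A closed connected minimal surface in the cylinder is a slice, so this limit would have area \(A\) rather than \(kA\).
\end{proof}

\end{document}
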